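\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\lv}{\mathfrak l}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathcal P}
\newcommand{\JJ}{\mathcal J}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\W}{\mathcal W}
\newcommand{\Sf}{\mathcal S_f}
\newcommand{\LL}{\mathsf L}
\newcommand{\MM}{\mathsf M}
\newcommand{\DS}{\mathrm{DS}}
\newcommand{\trig}{\mathrm{trig}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
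\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Affine vertex algebras and Cherednik modules]{Quasi-lisse affine vertex algebras and spherical Cherednik modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the simple affine vertex algebras $L_k(\g)$ of simply-laced type at the levels $k=-h+p/q$, where $p>h/2$ is an elliptic regular number. These algebras are attached to Argyres--Douglas theories, and they are non-admissible unless $p=h$.

We prove that the Cartan subquotients of Zhu's algebra and of Zhu's $C_2$--algebra of $L_k(\g)$ are the simple spherical modules of the trigonometric and the rational Cherednik algebra with parameter $q/p$. This establishes a Hikita--Nakajima form of the mirror symmetry proposed by Shan, Xie and Yan, for every denominator $q$. We also show that the nilpotency index of the conformal vector is one more than the rank of the theory, and we prove the inequality of Deb, Meneghelli and Rastelli for the Drinfeld--Sokolov reductions of standard Levi type.
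\end{abstract}
\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra of type $A$, $D$ or $E$, with rank $r$, Coxeter number $h$, root system $\Phi$ and Weyl group $W$. Let $L_k(\g)$ be its simple affine vertex algebra of level $k$. Throughout the paper $(\g,p)$ is a pair from Table~\ref{table}, $q\ge1$ is coprime to $p$, and
\[
k=-h+\frac pq,\qquad c=\frac qp,\qquad d=c\,|\Phi^+|-\frac r2 .
\]
The numbers $p$ are the elliptic regular numbers of $W$ which exceed $h/2$. In physics these levels correspond to the untwisted Argyres--Douglas theories with coprime data, one full puncture, and no mass parameter at the irregular puncture (cf.\ \cite{WX}). The rank of such a theory is $d$.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|l|c|}
\hline
$\g$ & $p$ & pairs $(\lambda,n)$ & $D$\\ \hline
any & $h$ & $(\theta,1)$ & $1$\\
$D_{2m}$, $m\ge2$ & $2m$ & $(2\omega_1,2)$, $(2\omega_{2m-1},m)$, $(2\omega_{2m},m)$ & $\frac m2\binom{2m}{m}$\\
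$E_6$ & $9$ & $(\omega_1+\omega_6,2)$ & $8$\\
$E_7$ & $14$ & $(\omega_6,2)$ & $9$\\
$E_8$ & $24$ & $(\omega_1,2)$ & $10$\\
$E_8$ & $20$ & $(\omega_7,3)$ & $54$\\ \hline
\end{tabular}
\medskip
\caption{The last two columns are used in Theorems \ref{sing} and \ref{main}.}\label{table}
\end{table}

The following is known about these vertex algebras.
\begin{itemize}
\item For $p=h$ the level is boundary admissible. The irreducible highest weight modules were classified in \cite{Ar16}. Shan, Xie and Yan \cite{SXY1,SXY2} matched them with the fixed points of an affine Springer fibre, and their modular data with a representation of a double affine Hecke algebra.
\item The other levels are non-admissible. Most cases with $q=1$ were studied in \cite{Pe,AM,AKMPP}. Quasi-lisseness for all $q$ is proved in \cite{ADS}, generators of maximal ideals are treated in \cite{Max}, and a list of simple modules is conjectured in \cite{SYZ}.
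\item For $(\g,p,q)=(D_4,4,3)$, Adamovi\'c and Vukorepa \cite{AV} found by computer the projections of the singular vectors to Zhu's algebra and to Zhu's $C_2$--algebra. They obtained $405$ highest weights.
\end{itemize}

Write $A$ and $R$ for Zhu's algebra and Zhu's $C_2$--algebra of $L_k(\g)$. Their \emph{Cartan subquotients}
\[
B(A)=A/(\n_-A+A\n_+),\qquad B(R)=R/(\n_-+\n_+)R
\]
are quotient rings of $\PP=\C[\h]$. The points of $\Spec B(A)$ are the highest weights of $L_k(\g)$, and the ring itself also records their multiplicities.

Let $\mathrm{Sp}$ be the affine Springer fibre, in the affine flag variety, of a homogeneous element of slope $c$. It is a projective variety of dimension $d$ with an action of $\C^*$. Specialize the equivariant parameter in $H^*_{\C^*}(\mathrm{Sp})$ to $1$. Let $H_{\mathrm{Ch}}$ be the subalgebra generated by the Chern classes of the line bundles attached to weights of $\g$, filtered by the degree in these classes.

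The \emph{nilpotency index} $\mathrm{nil}(V)$ of a conformal vertex algebra $V$ is the least $j$ such that the $j$-th power of the conformal vector vanishes in Zhu's $C_2$--algebra $R_V$.

\begin{conj}\label{conj}
\leavevmode
\begin{itemize}
\item[(1)] $B(A)\cong H_{\mathrm{Ch}}$ and $B(R)\cong\gr H_{\mathrm{Ch}}$ as algebras.
\item[(2)] If $V$ is the vertex algebra of a $4d$ $N=2$ superconformal theory, then the rank of the theory is at most $\mathrm{nil}(V)-1$.
\end{itemize}
\end{conj}

Assertion (1) is our formulation of the proposal in \cite{SXY1} that Zhu's algebras should match the cohomology of the Coulomb branch. It is modelled on the conjectures of Hikita and Nakajima in three dimensions (cf.\ \cite{Hi,KTWWY}). Assertion (2) was proposed, on the basis of examples, by Deb, Meneghelli and Rastelli \cite{DMR}.

Let $\LL_c$ and $\LL_c^{\trig}$ be the simple quotients of the polynomial representation $\PP$ of the rational and of the trigonometric Cherednik algebra. Our first theorem is the following.

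\begin{theorem}\label{main}
For all $(\g,p,q)$ as above we have:
\begin{itemize}
\item[(1)] $B(R)=\LL_c$ and $B(A)=\LL_c^{\trig}$, as quotient rings of $\PP$.
\item[(2)] The natural map $B(R)\to\gr B(A)$ is an isomorphism, and $\dim B(A)=Dq^r$.
\item[(3)] Conjecture \ref{conj}(1) holds.
\end{itemize}
\end{theorem}

The proof needs no formula for a singular vector when $q>1$. It has three steps.
\begin{itemize}
\item We obtain singular vectors which generate \emph{small} $\g$--modules, that is, modules in which twice a root is not a weight.
\item We project them to Zhu's algebra and to Zhu's $C_2$--algebra, as in \cite{AdM,Pe,AV}. We show that the affine Weyl group acts on the resulting polynomials by Demazure--Lusztig operators. Hence their leading terms are killed by the Dunkl operators.
\item We show that these polynomials generate the maximal submodule of $\PP$, and that the singular vectors generate the maximal ideal of $V^k(\g)$.
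\end{itemize}
For the finite Weyl group, the symmetry in the second step is known from generalized Harish-Chandra isomorphisms \cite{Od,KNV}. The point here is that it also holds for the affine reflection. The statement about leading terms can alternatively be deduced from the Casimir equation of \cite[Lemma 2.1]{ADS}, since on small modules the Casimir connection is of Knizhnik--Zamolodchikov type (cf.\ \cite{MTL}).

Now let $\lv\supset\h$ be a Levi subalgebra, with Weyl group $W_\lv$ and with $b$ positive roots. Let $f$ be a regular nilpotent element of $\lv$, and put $\W=H^0_{\DS,f}(L_k(\g))$. The corresponding theory has rank $d-b$, which is half the dimension of its Hitchin moduli space (cf.\ \cite{SXY1}). Let $B(R_\W)$ be the coordinate ring of the scheme $\Spec R_\W\cap\lv$.

\begin{theorem}\label{index}
We have:
\begin{itemize}
\item[(1)] $R^{\g}\cong\gr(A^{\g})\cong\LL_c^W$, and $\mathrm{nil}(L_k(\g))=d+1$.
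\item[(2)] As a $\PP^{W_\lv}$--module, $B(R_\W)$ is the sign-isotypic part of $\LL_c$ for $W_\lv$.
\item[(3)] If $\W\ne0$, then $\mathrm{nil}(\W)\ge d-b+1$. Equality holds when $f$ is principal.
\end{itemize}
In particular, Conjecture \ref{conj}(2) holds for these vertex algebras.
\end{theorem}

We prove this in Section~\ref{sec-index}, by combining Theorem~\ref{main} with Broer's restriction theorem. We do not treat numerators $p\le h/2$, or nilpotent elements which are not regular in a Levi subalgebra.

\section{Preliminaries}

\subsection{Affine vertex algebras}
Fix a triangular decomposition $\g=\n_-\oplus\h\oplus\n_+$. We identify $\h$ with $\h^*$ by the invariant form for which roots have squared length $2$. The simple roots $\alpha_i$ and the fundamental weights $\omega_i$ are numbered as in Bourbaki, $\theta$ is the highest root, and $V(\lambda)$ is the simple $\g$--module of highest weight $\lambda$. Put $t=k+h=1/c$.

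Let $V^k(\g)$ be the universal affine vertex algebra. A singular vector of $\g$--weight $\lambda$ has conformal weight $(\lambda|\lambda+2\rho)/2t$. Let $E\subset V^k(\g)$ be the $\g$--module generated by a singular vector, let $\Delta$ be its conformal weight, and let $E_0$ be its zero weight space. For $v\in E$ write $Y(v,z)=\sum_j v_jz^{-j-\Delta}$. Since the positive modes of $\g$ kill $E$, the commutator formula gives
\begin{equation}\label{loop}
[y(i),v_j]=(y\cdot v)_{i+j}\qquad(y\in\g,\ v\in E,\ i,j\in\Z).
\end{equation}

\subsection{Zhu's algebra}\label{sub-zhu}
Zhu's algebra of $V^k(\g)$ is $U(\g)$, and that of $V^k(\g)/\langle E\rangle$ is the quotient of $U(\g)$ by the two-sided ideal generated by the image $E'$ of $E$ (cf.\ \cite{FZ,AdM}).

For $v\in E_0$, the operator $v_0$ acts on a highest weight vector of level $k$ and $\g$--weight $\mu$ by a scalar $p_v(\mu+\rho)$, where $p_v\in\PP$ has degree at most $\Delta$. We use the same $\rho$--shift to identify $U(\g)/(\n_-U(\g)+U(\g)\n_+)$ with $\PP$.

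Since $E'$ is stable under the adjoint action,
\[
U(\g)E'U(\g)=U(\g)E'\subset\n_-U(\g)+U(\h)E'+U(\g)\n_+ .
\]
Therefore the Cartan subquotient of Zhu's algebra of $V^k(\g)/\langle E\rangle$ is $\PP/(p_v : v\in E_0)$.

\subsection{Zhu's $C_2$--algebra}\label{sub-c2}
Let $\sigma:V^k(\g)\to R_{V^k(\g)}=\C[\g]$ be the projection. The ideal $\langle E\rangle$ is obtained from $E$ by applying negative modes, so the $C_2$--algebra of $V^k(\g)/\langle E\rangle$ is $\C[\g]/(\sigma(E))$. Its Cartan subquotient is $\PP/(P_v : v\in E_0)$, where $P_v=\sigma(v)|_\h$. The map $P:E_0\to\PP$ is $W$--equivariant, and $P_v$ is the component of $p_v$ of degree $\Delta$.

At a non-critical level, $\sigma$ does not vanish on any non-zero singular vector \cite{AJM}. Since the conjugates of $\h$ are dense in $\g$, we get
\begin{equation}\label{nonzero}
P(E_0)\neq0 .
\end{equation}

\subsection{Cherednik algebras}
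Consider the Dunkl operators
\[
D_u=\partial_u-c\sum_{\alpha\in\Phi^+}(\alpha|u)\,\alpha^{-1}(1-s_\alpha),\qquad u\in\h .
\]
The rational Cherednik algebra is generated by $\PP$, $W$ and the $D_u$. It has standard modules $\MM_c(\tau)$, indexed by the irreducible $W$--modules, and $\MM_c(\mathrm{triv})=\PP$. A homomorphism $\MM_c(\tau)\to\PP$ is the same as a $W$--map $\tau\to\PP$ whose image is killed by all $D_u$. Such an image is homogeneous, and its degree is the scalar by which $c\sum_{\alpha>0}(1-s_\alpha)$ acts on $\tau$. The module $\PP$ has a unique maximal submodule $N_c$, which is graded, and $\LL_c=\PP/N_c$.

We shall use the following results.
\begin{itemize}
\item[(C1)] If $p=h$, then $N_c$ is generated by a copy of $\h$ in degree $q$, and $\dim\LL_c=q^r$ \cite{BEG}.
\item[(C2)] If $p>2$, there is an equivalence between the categories $\mathcal O$ for the parameters $1/p$ and $q/p$ which preserves standard modules. It sends $\MM_{1/p}(\tau)$ to $\MM_{q/p}(\tau)$, except possibly for the characters of degree $512$ in type $E_7$ and $4096$ in type $E_8$. If $\LL_{1/p}$ is finite-dimensional, then $\dim\LL_{q/p}=q^r\dim\LL_{1/p}$ \cite[Section 5]{Ro}.
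\end{itemize}

Put $Q(x)=(x|x)$ and $\nabla=\sum_i D_{u_i}^2$, where $u_i$ is an orthonormal basis of $\h$. These operators commute with $W$, and $[\nabla,Q]=4(\deg-\,d)$.

\begin{lemma}\label{sl2}
Let $F\notin N_c$ be homogeneous of degree $b$, with $\nabla F=0$. Then $Q^jF\notin N_c$ for $0\le j\le d-b$. If $\dim\LL_c<\infty$, then $b\le d$ and $Q^{d-b+1}F\in N_c$.
\end{lemma}

\begin{proof}
We have $\nabla(Q^jF)=4j(b-d+j-1)Q^{j-1}F$. So the least $j$ with $Q^jF\in N_c$, if there is one, equals $d-b+1$.
\end{proof}

Next consider the affine functions $a_i(x)=(\alpha_i|x)$ for $1\le i\le r$, and $a_0(x)=t-(\theta|x)$. The reflections $s_0,\dots,s_r$ in their zero sets generate $W_{\mathrm{aff}}=W\ltimes t\Z\Phi$. Write $\bar w\in W$ for the linear part of $w\in W_{\mathrm{aff}}$. The Demazure--Lusztig operators
\[
T_i=s_i+a_i^{-1}(1-s_i),\qquad 0\le i\le r,
\]
define an action $w\mapsto T_w$ of $W_{\mathrm{aff}}$ on $\PP$. They satisfy
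\begin{equation}\label{leibniz}
T_i(FG)=s_i(F)\,T_i(G)+a_i^{-1}(F-s_iF)\,G .
\end{equation}
Together with multiplication by $\PP$, they give the polynomial representation of the trigonometric Cherednik algebra. It has a unique simple quotient $\LL_c^{\trig}$ (cf.\ \cite{VV,OY}). We need one geometric result.
\begin{itemize}
\item[(C3)] For $p$ an elliptic regular number, the trigonometric Cherednik algebra acts on the specialization of $H^*_{\C^*}(\mathrm{Sp})$, with $\PP$ acting through the Chern classes. The submodule $H_{\mathrm{Ch}}$ generated by $1$ is $\LL_c^{\trig}$ \cite{OY}; see also \cite{VV}.
\end{itemize}

The next lemma is the usual degeneration to the rational case. We prove it in order to fix the parameter.

\begin{lemma}\label{degen}
Let $w$ be the translation by $t\beta$, where $\beta\in\Z\Phi$. Then $T_w-1$ lowers degrees, and its component of degree $-1$ is $-tD_\beta$. Consequently, if a proper ideal $\mathcal K\subset\PP$ is stable under all $T_i$, then $\gr\mathcal K\subset N_c$.
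\end{lemma}

\begin{proof}
For an affine root $a=\alpha+jt$ put $\partial^a=a^{-1}(1-s_a)$. This operator lowers degrees, and its component of degree $-1$ is $\partial^\alpha$. Since $T_i=(1-\partial^{a_i})s_i$, a reduced expression for $w$ gives
\[
T_w=(1-\partial^{b_1})\cdots(1-\partial^{b_l})\,w,
\]
where $b_1,\dots,b_l$ are the positive affine roots which $w^{-1}$ makes negative. Exactly $\max(0,-(\alpha|\beta))$ of them have linear part $\alpha$. Moreover $(wF)(x)=F(x-t\beta)$. So the component of degree $-1$ is
\[
-t\partial_\beta+\sum_{\alpha:\,(\alpha|\beta)<0}(\alpha|\beta)\,\partial^\alpha=-tD_\beta .
\]
The operator $T_i$ induces $\bar s_i$ on $\gr\PP$. Hence $\gr\mathcal K$ is a proper ideal stable under $W$ and the Dunkl operators.
\end{proof}

\section{Affine vertex algebras at level $-h+p/q$}

\begin{theorem}\label{sing}
For each pair $(\lambda,n)$ in the row of $(\g,p)$ in Table~\ref{table}, $V^k(\g)$ has a singular vector of $\g$--weight $\lambda$ and conformal weight $nq$. Let $\widetilde L_k(\g)$ be the quotient of $V^k(\g)$ by the ideal which these vectors generate. They can be chosen so that $\widetilde L_k(\g)$ is simple if and only if $\widetilde L_{p-h}(\g)$ is simple.
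\end{theorem}

\begin{proof}
Let first $q=1$. For $p=h$ the level is $0$, and the vector is $e_\theta(-1)\mathbf 1$. For $D_{2m}$ the first vector is given in \cite{Pe}, and the other two are the Pfaffian vectors of \cite{AKMPP}. The next three rows are the levels $-h/6-1$, which are treated in \cite{AM}. The last row is Lemma~\ref{E8} below.

For general $q$ we use Fiebig's equivalence, as in \cite{JS,ADS}. The integral real roots of $k\Lambda_0$ are $\alpha+jq\delta$, and
\[
(k\Lambda_0+\widehat\rho\,|\,\alpha+jq\delta)=(\rho|\alpha)+jp .
\]
Thus the integral Weyl group, as a Coxeter group, does not depend on $q$. The same holds for the stabilizer of $k\Lambda_0+\widehat\rho$ and for the finite parts of the weights in its orbit.

By \cite{Fi}, the blocks of the category $\mathcal O$ containing the vacuum modules of levels $p-h$ and $k$ are therefore equivalent. Verma modules correspond to Verma modules with the same highest $\g$--weight. A Weyl module is the largest quotient of a Verma module whose simple subquotients have dominant integral highest $\g$--weights, so Weyl modules correspond as well.

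Singular vectors are homomorphisms from Weyl modules to the vacuum module. We transport them, together with their joint cokernel. The formula for the conformal weight shows that it is multiplied by $q$.
\end{proof}

\begin{remark}
All modules $V(\lambda)$ in Table~\ref{table} are small. For $2\omega_{2m-1}$ and $2\omega_{2m}$, the standard coordinates of every weight lie in $\{0,\pm1\}$. In the other cases $(\lambda|\lambda)\le6<8$.
\end{remark}

\begin{proposition}\label{hecke}
Let $E\subset V^k(\g)$ be a small $\g$--module generated by a singular vector. Then for all $v\in E_0$,
\[
T_wp_v=p_{\bar wv}\quad(w\in W_{\mathrm{aff}}),\qquad D_uP_v=0\quad(u\in\h).
\]
If $x\in\h$ is a common zero of the polynomials $p_v$ and $a_i(x)\ne1$, then $s_ix$ is also a common zero.
\end{proposition}

\begin{proof}
Fix $0\le i\le r$, and let $e_i,f_i$ be the Chevalley generators of $\widehat\g$. Thus $e_0=f_\theta(1)$ and $f_0=e_\theta(-1)$. Put $\alpha=\alpha_i$ if $i\ne0$, and $\alpha=\theta$ if $i=0$.

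Since $E$ is small, $E_0=E_0^+\oplus E_0^-$. Here $E_0^+$ consists of invariants of the $\mathfrak{sl}_2$--subalgebra attached to $\alpha$, and $E_0^-$ consists of zero weight vectors of its three-dimensional submodules. The reflection $s_\alpha=\bar s_i$ acts on $E_0^\pm$ by $\pm1$.

Let $x=\mu+\rho$ be such that $\ell=a_i(x)$ is a positive integer. Let $1_\mu$ be the generator of the Verma module for $\widehat\g$ of level $k$ and $\g$--weight $\mu$. Then $f_i^\ell1_\mu$ is a non-zero singular vector of $\g$--weight $s_ix-\rho$, so
\[
v_0f_i^\ell1_\mu=p_v(s_ix)\,f_i^\ell1_\mu .
\]
If $v\in E_0^+$, then $v_0$ commutes with $f_i$ by \eqref{loop}, and hence $p_v(s_ix)=p_v(x)$.

Let $v\in E_0^-$, and put $F=[f_i,v_0]$. By \eqref{loop}, $[f_i,F]=0$ and $[e_i,F]=2v_0$. The weight space containing $F1_\mu$ is spanned by $f_i1_\mu$, so $F1_\mu=\kappa f_i1_\mu$ for some scalar $\kappa$. Applying $e_i$ gives $(\ell-1)\kappa=2p_v(x)$. From
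\[
v_0f_i^\ell=f_i^\ell v_0-\ell f_i^{\ell-1}F
\]
we get $p_v(s_ix)=p_v(x)-\ell\kappa$. Therefore $(\ell-1)p_v(s_ix)=-(\ell+1)p_v(x)$.

The points $x$ under consideration are Zariski dense in $\h$. We obtain the polynomial identities
\begin{equation}\label{symm}
s_ip_v=p_v\quad(v\in E_0^+),\qquad (a_i-1)\,s_ip_v=-(a_i+1)\,p_v\quad(v\in E_0^-).
\end{equation}
Since $T_ip_v=a_i^{-1}\bigl((a_i-1)s_ip_v+p_v\bigr)$, they say that $T_ip_v=\pm p_v$ for $v\in E_0^\pm$. This proves the first formula.

In particular $(T_w-1)p_v=0$ for every translation $w$, so the second formula follows from Lemma~\ref{degen}. The assertion about zeros is immediate from \eqref{symm}.
\end{proof}

Let $\JJ$ and $J$ be the ideals of $\PP$ generated by the $p_v$ and by the $P_v$ respectively, where $v\in E_0$ and $E$ runs over the modules from Theorem~\ref{sing}. By Subsections \ref{sub-zhu} and \ref{sub-c2}, the two Cartan subquotients for $\widetilde L_k(\g)$ are $\PP/\JJ$ and $\PP/J$.

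The ideal $\JJ$ is proper, because the vacuum module gives the zero $x=\rho$. It is stable under all $T_i$, by \eqref{leibniz} and Proposition~\ref{hecke}. So Lemma~\ref{degen} gives
\begin{equation}\label{sandwich}
J\subset\gr\JJ\subset N_c .
\end{equation}

\begin{proposition}\label{radical}
We have $J=\gr\JJ=N_c$ and $\dim\LL_c=Dq^r$.
\end{proposition}

\begin{proof}
If $p=h$, then $P(E_0)$ is a non-zero $W$--submodule of $N_c$ in degree $q$, by \eqref{nonzero} and \eqref{sandwich}. The claim follows from (C1). Assume from now on that $p\ne h$.

\smallskip
\emph{Step 1: the ideal $J$ for $q=1$.} In type $E$, let $H_b\subset\PP$ be the space of polynomials of degree $b$ which are killed by the ordinary Laplacian. The $W$--modules $H_0,H_1,H_2$ are irreducible, and so is $H_3$ in type $E_8$, where it has dimension $112$.

The singular vector has conformal weight $d+1\in\{2,3\}$, and
\[
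\PP_{d+1}=H_{d+1}\oplus QH_{d-1}
\]
is a sum of two non-isomorphic irreducible modules. By Lemma~\ref{sl2}, $Q^d\notin N_c$, so $QH_{d-1}\not\subset N_c$. Now \eqref{nonzero} and \eqref{sandwich} force $J=(H_{d+1})$. We also recall that $H_1H_b=H_{b+1}\oplus QH_{b-1}$ for $b\ge1$.

In type $D_{2m}$ we have $d=m-1$. Let $x_1,\dots,x_{2m}$ be the standard coordinates on $\h$, and let $H_b$ be the span of the monomials $x_S=\prod_{i\in S}x_i$ with $|S|=b$. View $X\in\g$ as an element of $\bigwedge^2\C^{4m}$.

For the first singular vector, $\sigma(E)$ is spanned by the entries of the traceless part of $X^2$. For the two Pfaffian vectors together, it is spanned by the coordinates of $X^{\wedge m}$. Restricting to $\h$, we find that $J$ is generated by $H_{d+1}$ and the differences $x_i^2-x_j^2$.

In both types the following statements hold.
\begin{itemize}
\item[(a)] Modulo $J$, the ring $\PP$ is spanned by the spaces $Q^jH_b$ with $b+j\le d$.
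\item[(b)] For $b\le d$, the ideal $J+(H_b)$ contains $Q^b$.
\item[(c)] For $b\le d$, the $W$--module $H_b$ is irreducible and does not occur in $\PP$ in lower degree.
\end{itemize}
In type $E$ they follow from the facts just recalled. In type $D$, (a) and (b) hold because, modulo $J$, each factor $Q$ may be replaced by $2m\,x_i^2$ for any $i$. For (c), the monomials $x_S$ with $|S|<m$ afford distinct characters of the group of even sign changes, each in its lowest possible degree, and those of a given degree are permuted transitively.

\smallskip
\emph{Step 2: the case $q=1$.} Let $b\le d$. Since $Q^d\notin N_c$, statement (b) gives $H_b\not\subset N_c$. By (c), $\nabla H_b=0$. So Lemma~\ref{sl2} shows that $Q^jH_b$ injects into $\LL_c$ whenever $b+j\le d$.

These spaces are pairwise non-isomorphic as graded $W$--modules, so their sum injects as well. By (a) we conclude that $J=N_c$, and
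\[
\dim\LL_c=\sum_{b=0}^d(d+1-b)\dim H_b=D .
\]
Indeed, the sum is $r+2$ in type $E$ with $d=1$, and it is $3+16+35$ for $(E_8,20)$. In type $D$ it is $\sum_{b<m}(m-b)\binom{2m}{b}=\frac m2\binom{2m}m$.

\smallskip
\emph{Step 3: general $q$.} The dimension formula follows from (C2).

In type $E$, Step 2 says that $N_{1/p}$ is a quotient of $\MM_{1/p}(H_{d_1+1})$, where $d_1$ is the value of $d$ at $q=1$. By (C2), $N_c$ is generated by one irreducible $W$--module in degree $(d_1+1)q=nq$. By \eqref{nonzero} and \eqref{sandwich}, this module is $P(E_0)$.

In type $D$, the module $N_{1/p}$ is generated by three non-isomorphic irreducible $W$--modules $\tau$. They are spanned by the $x_i^2-x_j^2$, by the $x_S+x_{S^c}$ and by the $x_S-x_{S^c}$, where $|S|=m$. Each occurs once in its degree, so $\Hom(\MM_{1/p}(\tau),\PP)$ is one-dimensional.

These three modules are the spaces $P(E_0)$ for $q=1$. Their dimensions are $2m-1$, $\frac12\binom{2m}m$ and $\frac12\binom{2m}m$, which are also the dimensions of the three spaces $E_0$. Hence $E_0\cong\tau$ in each case, and this holds for all $q$ because $E\cong V(\lambda)$.

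By (C2), each space $\Hom(\MM_c(\tau),\PP)$ is one-dimensional, and the three images generate $N_c$. By Proposition~\ref{hecke} and \eqref{nonzero}, the maps $P:E_0\to\PP$ give non-zero elements of these spaces. Thus $J=N_c$.
\end{proof}

\begin{corollary}\label{ordinary}
Let $q=1$, and let $\ZZ\subset\h$ be the zero set of $\JJ$. If $\lambda$ is dominant integral and $\lambda+\rho\in\ZZ$, then $\lambda=0$.
\end{corollary}

\begin{proof}
For $\nu\in W\lambda$, let $w$ be the shortest element of $W$ with $w\lambda=\nu$, and put $x_\nu=w(\lambda+\rho)$. We claim that $x_\nu\in\ZZ$, by induction on the length of $w$. Write $w=s_iw'$ with $w'$ shorter. Then $w'$ is the shortest element for $w'\lambda$, the root $w'^{-1}\alpha_i$ is positive, and $(w'\lambda|\alpha_i)\ge1$. So $a_i(w'(\lambda+\rho))\ge2$, and Proposition~\ref{hecke} applies.

The points $x_\nu$ are distinct, so $|W\lambda|\le|\ZZ|\le D$. A non-zero weight has at least two conjugates, and at least $27$, $56$, $240$ in types $E_6$, $E_7$, $E_8$. This settles all rows except $(D_{2m},2m)$.

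For that row, let $S$ be a set of pairwise orthogonal simple roots such that $\pi_S=\prod_{\alpha_i\in S}a_i$ lies in $N_c$. Put $F=\prod_{\alpha_i\in S}(a_i-1)$. Then $T_iF=-F$ for $\alpha_i\in S$.

If $F\notin\JJ$, the leading term of its class is a non-zero element of $\gr(\PP/\JJ)=\LL_c$ on which each of these $s_i$ acts by $-1$. But every such element is a multiple of $\pi_S$, which is zero in $\LL_c$. Hence $F\in\JJ$, and so $F(x_\nu)=0$.

Now $a_i(x_\nu)=1$ means that $(\lambda+\rho|w^{-1}\alpha_i)=1$, which forces $(\nu|\alpha_i)=0$. Therefore $\pi_S$ vanishes on $W\lambda$. By Step 1 above, this applies to
\[
x_{2m-1}^2-x_{2m}^2\qquad\text{and}\qquad(x_1-x_2)\cdots(x_{2m-3}-x_{2m-2})(x_{2m-1}\pm x_{2m}).
\]
The first polynomial shows that all coordinates of $\lambda$ have the same absolute value $s$. Then $W\lambda$ contains $(s,-s,\dots,s,-s,s,\pm s)$ for one choice of sign, and the other two polynomials give $s=0$.
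\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\widetilde L_k(\g)=L_k(\g)$, by the argument used in \cite{Pe,AV}. By Theorem~\ref{sing} we may assume that $q=1$. A non-zero proper ideal of $\widetilde L_k(\g)$ contains a singular vector of positive conformal weight. Its $\g$--weight $\lambda$ is dominant integral and non-zero, and $\lambda+\rho\in\ZZ$. This contradicts Corollary~\ref{ordinary}.

Thus $B(R)=\PP/J$ and $B(A)=\PP/\JJ$. Proposition~\ref{radical} gives $B(R)=\LL_c$ and assertion (2).

If $\mathcal K\supset\JJ$ is a proper ideal stable under all $T_i$, then $\gr\mathcal K=\gr\JJ$ by Lemma~\ref{degen}, so $\mathcal K=\JJ$. Hence $B(A)$ is the simple quotient $\LL_c^{\trig}$. This proves (1), and (3) follows from (C3).
\end{proof}

\begin{remark}
For $L_{-14/3}(D_4)$ we get $\dim B(A)=6\cdot3^4=486$. The scheme $\Spec B(A)$ has $405$ points by \cite{AV}, so it is not reduced. In this case $d=7$, and Theorem~\ref{index} gives the nilpotency index $8$.
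\end{remark}

\section{Proof of Theorem \ref{index}}\label{sec-index}

\subsection{Zhu's $C_2$--algebra of the reduction}
Choose an $\mathfrak{sl}_2$--triple $(e,h_f,f)$ inside $\lv$, and let $\Sf=f+\g^e$ be the Slodowy slice. By \cite{Ar15},
\begin{equation}\label{slice}
\Spec R_\W=\Spec R\cap\Sf
\end{equation}
as schemes, and $\W\ne0$ if and only if $f\in\Spec R$.

In the reduction complex, the conformal vector is the Sugawara vector plus terms which contain a derivative (cf.\ \cite{KW}). So its class in $R_\W$ is the restriction of the function $(X|X)/2t$ on $\g$.

The intersection $\mathcal S=\Sf\cap\lv$ is the Kostant slice of $\lv$. Restriction of invariants gives isomorphisms
\[
\C[\mathcal S]\cong\C[\lv]^{\lv}\cong\PP^{W_\lv},
\]
and under them $(X|X)$ corresponds to $Q$.

\subsection{Ideals generated by small modules}
Let $\pi\in\PP$ be the product of the positive roots of $\lv$. A superscript $\sgn$ denotes the sign-isotypic part for $W_\lv$, so that $\PP^{\sgn}=\pi\PP^{W_\lv}$.

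Broer's theorem \cite{Br} says that for a small $\lv$--module $U$, restriction to $\h$ is an isomorphism
\begin{equation}\label{broer}
\Hom_\lv(U,\C[\lv])\cong\Hom_{W_\lv}(U_0,\PP).
\end{equation}

\begin{lemma}\label{cov}
Let $U$ be a small finite-dimensional semisimple $\lv$--module, and let $\varphi:U\to\C[\lv]$ be an $\lv$--map. Let $I_\varphi\subset\C[\lv]$ be the ideal generated by $\varphi(U)$, and let $J_\varphi\subset\PP$ be its restriction to $\h$. Then:
\begin{itemize}
\item[(i)] $I_\varphi^{\lv}$ corresponds to $J_\varphi^{W_\lv}$ under $\C[\lv]^\lv\cong\PP^{W_\lv}$.
\item[(ii)] $I_\varphi|_{\mathcal S}$ corresponds to $\pi^{-1}J_\varphi^{\sgn}$ under $\C[\mathcal S]\cong\PP^{W_\lv}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The invariants in $I_\varphi$ are the contractions of $\varphi$ with elements of $\Hom_\lv(U^*,\C[\lv])$. The invariants in $J_\varphi$ are the contractions of $\varphi|_\h$ with elements of $\Hom_{W_\lv}(U_0^*,\PP)$. These agree by \eqref{broer}, applied to $U^*$.

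(ii) Let $M$ be the module \eqref{broer}. By Kostant's theorem \cite{Ko}, it is free over $\PP^{W_\lv}$, and the values of a basis at any regular element of $\lv$ are linearly independent in $U^*$. All points of $\mathcal S$ are regular. So restriction embeds $M$ as a direct summand of $U^*\otimes\C[\mathcal S]$, and
\[
I_\varphi|_{\mathcal S}=\{\xi(\varphi) : \xi\in\Hom_{\PP^{W_\lv}}(M,\PP^{W_\lv})\}.
\]

The $\PP^{W_\lv}$--bilinear pairing
\[
(F,G)\longmapsto\pi^{-1}\sum_{w\in W_\lv}\sgn(w)\,w(FG)
\]
on $\PP$ is perfect, by Poincar\'e duality for the coinvariant algebra. It transforms by the sign character. Hence it identifies the dual of $M=(U_0^*\otimes\PP)^{W_\lv}$ with $(U_0\otimes\PP)^{\sgn}$.

An element $\sum_j u_j\otimes G_j$ of the latter space takes the value $|W_\lv|\,\pi^{-1}\sum_j G_j\,\varphi(u_j)|_\h$ on $\varphi$. Since $U_0\otimes\PP\to J_\varphi$ is surjective and equivariant, these values fill out $\pi^{-1}J_\varphi^{\sgn}$.
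\end{proof}

\subsection{Proof of Theorem \ref{index}}
Let $U$ be the direct sum of the modules $E$ from Theorem~\ref{sing}. Then $R=\C[\g]/(\sigma(U))$. The module $U$ is small for every Levi subalgebra $\lv$. For $\varphi=\sigma(\cdot)|_\lv$ we have $J_\varphi=N_c$, by Proposition~\ref{radical}.

Lemma~\ref{cov}(i) with $\lv=\g$ gives $R^\g\cong\LL_c^W$. The surjection $R\to\gr A$ restricts to a surjection $R^\g\to\gr(A^\g)$.

On the other hand, by the Harish-Chandra isomorphism, the image of $A^\g$ in $B(A)$ is $\PP^W/(\JJ\cap\PP^W)$. Since $\gr(\JJ\cap\PP^W)\subset N_c^W$, this image has dimension at least $\dim\LL_c^W$. So $R^\g\cong\gr(A^\g)$.

The class of the conformal vector lies in $R^\g$ and corresponds to $Q/2t$. Lemma~\ref{sl2} with $F=1$ shows that $\mathrm{nil}(L_k(\g))=d+1$. This proves (1).

By \eqref{slice} and Lemma~\ref{cov}(ii),
\[
B(R_\W)=\PP^{W_\lv}/\pi^{-1}N_c^{\sgn}.
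\]
Multiplication by $\pi$ identifies this with $\LL_c^{\sgn}$, which is assertion (2).

Assume finally that $\W\neq0$. Then $f$ is a point of $\Spec B(R_\W)$, so $\pi\notin N_c$. The polynomial $\nabla\pi$ is anti-invariant under $W_\lv$ and has smaller degree than $\pi$, so it is zero.

By Lemma~\ref{sl2}, the least $j$ with $Q^j\pi\in N_c$ is $d-b+1$. This is therefore the nilpotency index of the conformal vector in the quotient $B(R_\W)$ of $R_\W$. Hence $\mathrm{nil}(\W)\ge d-b+1$. If $f$ is principal, then $\lv=\g$ and $B(R_\W)=R_\W$, so equality holds. This proves (3). \qed

\section{The computation for $E_8$ at level $-10$}

It remains to supply the singular vector in the last row of Table~\ref{table}. The computation can be checked by hand.

\begin{lemma}\label{E8}
$V^{-10}(E_8)$ has a singular vector of $\g$--weight $\omega_7$ and conformal weight $3$.
\end{lemma}

\begin{proof}
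Let $I^1\supset I^2\supset\cdots$ be the Jantzen filtration of $V^{-10}(E_8)$, so that $I^1$ is the maximal ideal. The determinant formula for vacuum modules \cite{GK} gives
\[
\sum_{i\ge1}\ch I^i=\sum_{\substack{\alpha\in\Phi,\ j\ge1\\ n=20j-\hgt\alpha>0}}z^{jn}\chi(n\alpha),
\]
where $z$ records the conformal weight. Here $\chi(\mu)=0$ if $\mu+\rho$ is singular. Otherwise $w(\mu+\rho)=\lambda+\rho$ with $\lambda$ dominant, and $\chi(\mu)$ is $\sgn(w)$ times the character of the Weyl module with top $V(\lambda)$, placed in degree $0$.

A term with $jn\le3$ has $j=1$, since heights are at most $29$. If it is non-zero, then
\[
(\lambda|\lambda+2\rho)=2n(\hgt\alpha+n)=40n .
\]
The non-zero dominant weights with $(\lambda|\lambda+2\rho)\le120$ are $\omega_8$, $\omega_1$, $\omega_7$, with values $60$, $96$, $120$. So $n=3$, $\hgt\alpha=17$ and $\lambda=\omega_7$.

For such $\alpha$, the weight $\rho+3\alpha$ is singular if and only if some root $\beta$ of height $3$ satisfies $(\alpha|\beta)=-1$. Equivalently, $\eta-\alpha$ is a root for some root $\eta$ of height $20$. In the basis of simple roots, the roots of height $20$ are
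\[
\eta_1=22343321,\qquad\eta_2=12344321,
\]
and the roots of height $17$ are
\[
\gamma_1=22343210,\quad\gamma_2=12343211,\quad\gamma_3=12233321,\quad\gamma_4=12243221 .
\]
The differences
\[
\eta_1-\gamma_1=\alpha_6+\alpha_7+\alpha_8,\quad\eta_2-\gamma_2=\alpha_5+\alpha_6+\alpha_7,\quad\eta_1-\gamma_3=\alpha_1+\alpha_3+\alpha_4
\]
are roots. The differences $\eta_1-\gamma_4=\alpha_1+\alpha_3+\alpha_6$ and $\eta_2-\gamma_4=\alpha_3+\alpha_5+\alpha_6$ have disconnected support, so they are not roots.

Thus exactly one term of degree at most $3$ is non-zero. The lowest component of $I^1$ is therefore $V(\omega_7)$, in conformal weight $3$, and its highest weight vector is singular.
\end{proof}

\begin{thebibliography}{KTWWY}

\bibitem[ADS]{ADS} D. Adamovi\'c, X. Dai, K. Sun, Classification of quasi-lisse simple affine vertex algebras, arXiv:2611.12723.

\bibitem[AKMPP]{AKMPP} D. Adamovi\'c, V. G. Kac, P. M\"oseneder Frajria, P. Papi, O. Per\v se, An application of collapsing levels to the representation theory of affine vertex algebras, Int. Math. Res. Not. (2020).

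\bibitem[AdM]{AdM} D. Adamovi\'c, A. Milas, Vertex operator algebras associated to modular invariant representations for $A_1^{(1)}$, Math. Res. Lett. 2 (1995).

\bibitem[AV]{AV} D. Adamovi\'c, I. Vukorepa, A new quasi-lisse affine vertex algebra of type $D_4$, arXiv preprint (2025).

\bibitem[Ar1]{Ar15} T. Arakawa, Associated varieties of modules over Kac--Moody algebras and $C_2$-cofiniteness of $W$-algebras, Int. Math. Res. Not. (2015).

\bibitem[Ar2]{Ar16} T. Arakawa, Rationality of admissible affine vertex algebras in the category $\mathcal O$, Duke Math. J. 165 (2016).

\bibitem[AJM]{AJM} T. Arakawa, C. Jiang, A. Moreau, Simplicity of vacuum modules and associated varieties, J. \'Ec. polytech. Math. 8 (2021).

\bibitem[ArM]{AM} T. Arakawa, A. Moreau, Joseph ideals and lisse minimal $W$-algebras, J. Inst. Math. Jussieu 17 (2018).

\bibitem[BEG]{BEG} Yu. Berest, P. Etingof, V. Ginzburg, Finite-dimensional representations of rational Cherednik algebras, Int. Math. Res. Not. (2003).

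\bibitem[Br]{Br} A. Broer, The sum of generalized exponents and Chevalley's restriction theorem for modules of covariants, Indag. Math. 6 (1995).

\bibitem[DMR]{DMR} A. Deb, C. Meneghelli, L. Rastelli, The nilpotency index for $4d$ $\mathcal N=2$ SCFTs, arXiv:2503.05975.

\bibitem[Fi]{Fi} P. Fiebig, The combinatorics of category $\mathcal O$ over symmetrizable Kac--Moody algebras, Transform. Groups 11 (2006).

\bibitem[FZ]{FZ} I. Frenkel, Y. Zhu, Vertex operator algebras associated to representations of affine and Virasoro algebras, Duke Math. J. 66 (1992).

\bibitem[GK]{GK} M. Gorelik, V. Kac, On simplicity of vacuum modules, Adv. Math. 211 (2007).

\bibitem[Hi]{Hi} T. Hikita, An algebro-geometric realization of the cohomology ring of Hilbert scheme of points in the affine plane, Int. Math. Res. Not. (2017).

\bibitem[JS]{JS} C. Jiang, J. Song, Associated varieties of simple affine VOAs $L_k(sl_3)$ and $W$-algebras $W_k(sl_3,f)$, arXiv preprint.

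\bibitem[KW]{KW} V. Kac, M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, Adv. Math. 185 (2004).

\bibitem[KTWWY]{KTWWY} J. Kamnitzer, P. Tingley, B. Webster, A. Weekes, O. Yacobi, Highest weights for truncated shifted Yangians and product monomial crystals, J. Comb. Algebra 3 (2019).

\bibitem[KNV]{KNV} S. Khoroshkin, M. Nazarov, E. Vinberg, A generalized Harish-Chandra isomorphism, Adv. Math. 226 (2011).

\bibitem[Ko]{Ko} B. Kostant, Lie group representations on polynomial rings, Amer. J. Math. 85 (1963).

\bibitem[Max]{Max} Maximal ideals of universal affine vertex algebras, arXiv:2612.10317.

\bibitem[MTL]{MTL} J. Millson, V. Toledano Laredo, Casimir operators and monodromy representations of generalised braid groups, Transform. Groups 10 (2005).

\bibitem[OY]{OY} A. Oblomkov, Z. Yun, Geometric representations of graded and rational Cherednik algebras, Adv. Math. 292 (2016).

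\bibitem[Od]{Od} H. Oda, Generalization of Harish-Chandra's basic theorem for Riemannian symmetric spaces of non-compact type, Adv. Math. 208 (2007).

\bibitem[Pe]{Pe} O. Per\v se, A note on representations of some affine vertex algebras of type $D$, Glas. Mat. 48 (2013).

\bibitem[Ro]{Ro} R. Rouquier, $q$-Schur algebras and complex reflection groups, Mosc. Math. J. 8 (2008).

\bibitem[SXY1]{SXY1} P. Shan, D. Xie, W. Yan, Mirror symmetry for circle compactified $4d$ $\mathcal N=2$ SCFTs, arXiv:2306.15214.

\bibitem[SXY2]{SXY2} P. Shan, D. Xie, W. Yan, Verlinde algebras for $W$-algebras with boundary admissible levels, arXiv preprint (2024).

\bibitem[SYZ]{SYZ} P. Shan, W. Yan, Q. Zhao, Affine vertex algebras and an affine analog of Barbasch--Vogan's construction, arXiv:2608.00428.

\bibitem[VV]{VV} M. Varagnolo, E. Vasserot, Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case, Duke Math. J. 147 (2009).

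\bibitem[WX]{WX} Y. Wang, D. Xie, Codimension-two defects and Argyres--Douglas theories from outer-automorphism twist, Phys. Rev. D 100 (2019).

\end{thebibliography}

\end{document}
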